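\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}

\newcommand{\qedclaim}{\hfill $\diamond$ \medskip}
\newenvironment{proofclaim}{\noindent{\em Proof of the claim.}}{\qedclaim}
\newcommand{\step}[1]{\smallskip\noindent{\em #1}}
\newcommand{\sm}{\setminus}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title{Connectivity preservers of optimal size in digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every simple digraph on $n$ vertices has a spanning subdigraph with $O(kn)$ arcs and the same $j$-arc-connected components for all $j\leq k$. The bound is optimal up to an absolute constant. This extends a theorem of Nagamochi and Ibaraki to digraphs and closes a gap left open by Hoppenworth, Saranurak and Wang.
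\end{abstract}

Throughout, digraphs are finite and loopless, and paths are directed. We call a digraph \textit{simple} when no two arcs have the same tail and the same head. For $j\geq 0$, two vertices lie in the same \textit{$j$-component} if there are $j$ arc-disjoint paths from each of them to the other. By Menger's Theorem, the $j$-components partition the vertex set. A \textit{$k$-connectivity preserver} of a digraph $D$ is a spanning subdigraph with the same $j$-components as $D$ for every $j\leq k$. We say that $D$ is \textit{$k$-minimal} if it has no $k$-connectivity preserver other than itself. The same definitions apply to undirected graphs.

Replacing a graph by a sparse subgraph with the same connectivity is the first step of many algorithms. In the undirected case, the right size is given by a classical result of Nagamochi and Ibaraki \cite{NI}:

\begin{theorem}[\cite{NI}]
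For every $k\geq 1$, every graph on $n$ vertices has a $k$-connectivity preserver with at most $k(n-1)$ edges.
\end{theorem}

For digraphs, $O(kn)$ arcs are known to suffice when there is only one $k$-component (Dalmazzo \cite{Dal}), when only the components containing one given vertex have to be preserved (see Lov\'asz \cite{Lov} and Bansal, Choudhary, Dhanoa and Wardhan \cite{BCDW}), and when $k=2$ (Georgiadis, Italiano, Laura and Parotsidis \cite{GILP}). The general case is harder because the paths which hold a component together may run through any number of other components. Chakraborty and Choudhary \cite{CC} gave a bound which is subquadratic for fixed $k$. The best published bounds are due to Hoppenworth, Saranurak and Wang \cite{HSW}.

\begin{theorem}[\cite{HSW}]
For every $k\geq 1$, every simple digraph on $n$ vertices has a $k$-connectivity preserver with $O(k4^kn\log n)$ arcs, and one with $O(n\sqrt{kn})$ arcs.
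\end{theorem}

On the other hand, a $k$-connectivity preserver of the complete digraph on $n>k$ vertices has at least $kn$ arcs. Among the variants of $k$-connectivity preservers surveyed in \cite{HSW}, this is the only one for which the upper and lower bounds do not match, which leaves the following question.

\begin{problem}\label{pb}
Does every simple digraph on $n$ vertices have a $k$-connectivity preserver with $O(kn)$ arcs?
\end{problem}

We show that it does. The key idea comes from Lochet's proof \cite{Lochet} that large minimum outdegree forces an immersion of a transitive tournament. He covers a digraph by sets entered by few arcs, and observes by averaging that the private part of one of these sets sends few arcs to the others. We iterate this observation (Claim \ref{order}) to turn overlapping cuts into disjoint pieces, each of which is cut off by $O(k)$ arcs. The pieces are then decomposed recursively, with the boundary kept small as in the construction of directed tree-decompositions by Johnson, Robertson, Seymour and Thomas \cite{JRST}. Claims \ref{clean} and \ref{head} are uncrossing arguments in the style of Gomory and Hu \cite{GH} and of Lov\'asz \cite{Lov}, and Claim \ref{tensor} adapts the use of gammoids by Kratsch and Wahlstr\"om \cite{KW}. Apart from Menger's Theorem, the only result we need is that gammoids are linear matroids.

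\begin{theorem}[\cite{Mason,IP}]\label{gammoid}
Let $\Sigma$ be a set of vertices of a digraph. One can assign a vector of $\mathbb{R}^{|\Sigma|}$ to each vertex so that the vectors of a set $C$ are linearly independent if and only if there are $|C|$ vertex-disjoint paths, possibly of length $0$, from $\Sigma$ to $C$.
\end{theorem}

As in \cite{HSW}, deleting arcs one at a time as long as no $j$-component with $j\leq k$ changes produces, in polynomial time, a $k$-connectivity preserver which is $k$-minimal. The next theorem therefore answers Problem \ref{pb}. All constants hidden in the $O$ notation are absolute.

\begin{theorem}\label{main}
For every $k\geq 1$, every simple $k$-minimal digraph on $n$ vertices has $O(kn)$ arcs. If parallel arcs are allowed, a $k$-minimal digraph on $n$ vertices has $O(kn\log (2k))$ arcs.
\end{theorem}

\begin{proof}
Let $D$ be a $k$-minimal digraph with vertex set $V$. For $X\subseteq V$, the \textit{indegree} $d^-(X)$ and the \textit{outdegree} $d^+(X)$ are the numbers of arcs entering and leaving $X$, and the \textit{order} of $X$ is the smaller of the two. For all sets $X$ and $Y$,
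\begin{align}
d^-(X\cap Y)+d^-(X\cup Y)&\leq d^-(X)+d^-(Y), \label{sub}\\
d^-(X\sm Y)+d^+(Y\sm X)&\leq d^-(X)+d^+(Y), \label{posi}
\end{align}
and \eqref{sub} is strict if some arc goes from $X\sm Y$ to $Y\sm X$. Reversing all the arcs does not change the components, so each statement below has a \textit{dual}, which we use freely.

A \textit{class} is a $j$-component for some $0\leq j\leq k$. The \textit{level} $\ell(K)$ of a class $K$ is the largest such $j$. Any two classes are nested or disjoint. A set $X$ \textit{splits} $K$ if both $K\cap X$ and $K\sm X$ are non-empty, in which case $X$ has order at least $\ell(K)$. For a vertex $p$, a set is \textit{$p$-clean} if every class it splits contains $p$. Unions, intersections and complements of $p$-clean sets are $p$-clean.

\begin{claim}\label{clean}
Let $x$ and $y$ lie in the same $j$-component, where $j\leq k$. Every set $X$ of order at most $j$ which contains exactly one of $x$ and $y$ is $x$-clean.
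\end{claim}

\begin{proofclaim}
Taking the complement if necessary, assume $d^-(X)\leq j$. Suppose that $X$ splits a class $L$ with $x\notin L$. Then $\ell(L)\leq j$, so $x$ and $y$ lie in an $\ell(L)$-component $L'\neq L$. By Menger's Theorem, some set $Y$ with $d^-(Y)<\ell(L)$ contains one of $L,L'$ and is disjoint from the other. One of $X\cap Y$ and $X\cup Y$ splits $L$, and the other separates $x$ from $y$. Their indegrees add up to at least $\ell(L)+j$, contradicting \eqref{sub}.
\end{proofclaim}

Let $e$ be an arc. Deleting $e$ breaks some class, so by Menger's Theorem there are a class $K_e$ and a set $B$ such that
\[ e \text{ enters } B,\qquad B \text{ splits } K_e,\qquad d^-(B)=\ell(K_e). \]
We fix $K_e$, and call every such set $B$ a \textit{witness} of $e$. By Claim \ref{clean}, a witness is $p$-clean for all $p\in K_e$. In other words,
\begin{equation}\label{wit}
\text{every class split by a witness of $e$ contains $K_e$.}
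\end{equation}
We also fix one witness $B_e$. The vertices of $K_e\sm B_e$ are the \textit{sources} of $e$, and those of $K_e\cap B_e$ are its \textit{sinks}. Duality exchanges sources with sinks, and heads with tails. The next two claims bound the number of arcs arriving at a vertex and at a set.

\begin{claim}\label{head}
Let $v$ and $p$ be vertices and let $X\subseteq V$. Among the arcs with head $v$, at most $d^-(X)$ have their tail in $X$ and a source outside $X$, and at most $k$ have $p$ as a source.
\end{claim}

\begin{proofclaim}
If a set $Y$ misses a source of $e$, then $Y\cup B_e$ splits $K_e$, so $d^-(Y\cap B_e)\leq d^-(Y)$ by \eqref{sub}. Let $F$ be the first set of arcs and let $c$ be the number of arcs from $V\sm X$ to $v$. Start from $X\cup\{v\}$, which has indegree at most $d^-(X)+c$, and intersect it successively with the sets $B_e$ for $e\in F$. The indegree never increases, and the final set is entered by these $c$ arcs and by all the arcs of $F$. Hence $|F|\leq d^-(X)$. For the second set of arcs we do the same, starting from $B_f$ for one arc $f$ of that set.
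\end{proofclaim}

\begin{claim}\label{tensor}
Let $W\subseteq V$ have outdegree $c$, and let $F$ be a set of arcs entering $W$, each of which has a sink outside $W$.
\begin{enumerate}
\item[(a)] If each arc of $F$ has its tail in a set $X$ and a source outside $X$, then $|F|\leq c(c+d^-(X))$.
\item[(b)] If the arcs of $F$ have a common source $p$, then $|F|\leq c(c+k+1)$.
\end{enumerate}
\end{claim}

\begin{proofclaim}
In case (a), let $X'=X\sm W$. In case (b), let $X'=V\sm(W\cup\{p\})$ and remove from $F$ the arcs with tail $p$, of which there are at most $c$ by the dual of Claim \ref{head}. In both cases, each arc of $F$ now goes from $X'$ to $W$ and has a source outside $X'$.

Consider the auxiliary digraph whose vertices are the arcs of $D$ with an end in $X'$, and in which $g$ is joined to $g'$ when the head of $g$ is the tail of $g'$ and lies in $X'$. Let $\Sigma$ be the set of arcs entering $X'$, and let $\sigma(g)$ be the vectors given by Theorem \ref{gammoid}. For $e\in F$, let $C_e$ consist of the arcs which enter $B_e$ and have an end in $X'$, together with the arcs of $\Sigma$ with both ends in $B_e$. Note that $e\in C_e$.

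Take $d^-(B_e)$ arc-disjoint paths from a source of $e$ outside $X'$ to a sink of $e$. Every arc entering $B_e$ lies on one of them, and each path enters $B_e$ exactly once. From each arc of $C_e$ entering $B_e$, trace its path backwards until an arc of $\Sigma$ is met. These subpaths use no arc with both ends in $B_e$, so the vectors of $C_e$ are independent. In case (a), this gives $|C_e|\leq|\Sigma|\leq d^-(X)+c$. In case (b), an arc of $\Sigma$ with its tail in $B_e$ must leave $W$, so $|C_e|\leq k+c$.

Let $f\in F\sm\{e\}$ have an end in $B_e$. An auxiliary path from $\Sigma$ to $f$ either starts with an arc inside $B_e$ or uses an arc entering $B_e$. It cannot use $e$, whose head is not in $X'$. Thus it meets $C_e\sm\{e\}$, and so $\sigma(f)$ is spanned by the vectors of $C_e\sm\{e\}$. Hence there is a linear form $\alpha_e$ with $\alpha_e(\sigma(e))=1$ and $\alpha_e(\sigma(f))=0$ for all such $f$. The dual construction on $W$ gives vectors $\tau(f)\in\mathbb{R}^c$ and linear forms $\beta_e$ with $\beta_e(\tau(e))=1$ and $\beta_e(\tau(f))=0$ whenever $f\in F\sm\{e\}$ has an end outside $B_e$. Therefore $\alpha_e(\sigma(f))\,\beta_e(\tau(f))$ equals $1$ if $f=e$ and $0$ otherwise.

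Choose $e_1,\dots,e_q\in F$, with $q\leq c$, such that $\beta_{e_1},\dots,\beta_{e_q}$ span all the forms $\beta_e$. By the previous sentence, the vectors
\[ \big(\beta_{e_1}(\tau(f))\,\sigma(f),\ \dots,\ \beta_{e_q}(\tau(f))\,\sigma(f)\big),\qquad f\in F, \]
are linearly independent. The $i$th entry is zero unless $f=e_i$ or $f$ lies inside $B_{e_i}$, so it is always spanned by the vectors of $C_{e_i}$. It follows that $|F|\leq\sum_i|C_{e_i}|$, which gives both bounds.
\end{proofclaim}

We use Lochet's averaging argument in the following form.

\begin{claim}\label{order}
Every family of sets of indegree at most $k$ has an ordering $Z_1,\dots,Z_q$ in which each set $O_a=Z_a\cap(Z_1\cup\dots\cup Z_{a-1})$ has indegree at most $2k$.
\end{claim}

\begin{proofclaim}
The \textit{private part} of a member consists of its vertices which lie in no other member. An arc from the private part of one member to a vertex of another member enters the latter, so there are at most $kq$ such arcs. Since the private parts are disjoint, one of them sends at most $k$ of these arcs. Let $Z_q$ be the corresponding member. An arc entering $O_q$ either enters $Z_q$ or is one of these at most $k$ arcs. We order the other members by induction.
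\end{proofclaim}

The main step is to cut $V$ into parts so that every arc can be charged to one of them. For a function $\omega$ on vertices, $\omega(X)$ denotes its sum over $X$.

\begin{claim}\label{parts}
Let $\omega:V\to\mathbb{R}_{\geq0}$ satisfy $\omega(V)=42k$. There are a vertex $r$ and a family of disjoint sets, called parts, such that every class avoiding $r$ lies in a part, and the following holds. Each part $P$ satisfies $\omega(P)\leq 28k$ and $P=U_P\sm O_P$, where $O_P\subseteq U_P$ are $r$-clean sets of indegree at most $3k$. It comes with a set $E_P$ of at most $2k$ arcs and a family $\mathcal{Y}_P$ of at most three vertex sets. For every arc $e=uv$ with $r\notin K_e$, some part $P$ satisfies one of the following:
\begin{enumerate}
\item[(i)] $u\in P$ and $K_e\subseteq U_P$, or $v\in P$ and $K_e\cap O_P=\emptyset$;
\item[(ii)] $K_e\subseteq P$ and $e\in E_P$;
\item[(iii)] $K_e\subseteq P$, $u\in O_P$ and $v\notin U_P$;
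\item[(iv)] for some $Y\in\mathcal{Y}_P$ disjoint from $K_e$, either $u\in P\cap Y$ and $d^+(Y)\leq 2k$, or $v\in P\cap Y$ and $d^-(Y)\leq 2k$.
\end{enumerate}
\end{claim}

\begin{proofclaim}
Call a set $X$ \textit{light} if $\omega(X)<14k$, and \textit{coherent} if it has order at most $k$ and is $p$-clean for some $p$. Suppose first that neither a coherent set $X$ nor its complement is light. We may assume $d^-(X)\leq k$. Choose $r$ such that $X$ is $r$-clean, and take the two parts given by $(O_P,U_P)=(\emptyset,X)$ and $(X,V)$. A class avoiding $r$ is contained in $X$ or disjoint from it, so (i) always holds. From now on we assume that every coherent set is light or has a light complement. In particular, a coherent set which is the union of two light sets is light.

\step{Choice of $r$.}
Let $\kappa_0(x)$ be the least order of a light coherent set containing $x$, or $\infty$ if there is none. Choose $r$ with $\kappa_0(r)$ maximum. Call a set \textit{small} if it is light, $r$-clean and of order at most $k$. We show that every class $K$ avoiding $r$ lies in a small set.

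Let $y\in K$, and let $j<\ell(K)$ be the largest integer such that $y$ and $r$ lie in the same $j$-component. Some set $X$ of order $j$ contains $K$ but not $r$, and it is $r$-clean by Claim \ref{clean}. If $X$ is light we are done. Otherwise $V\sm X$ is light, so $\kappa_0(y)\leq\kappa_0(r)\leq j$. Let $Y$ be a light coherent set of order $\kappa_0(y)$ containing $y$. It contains $K$, so it remains to see that it is $r$-clean. If $r\notin Y$, this follows from Claim \ref{clean}.

Assume that $r\in Y$. Then $Y$ has order $\kappa_0(r)$, and by duality we may assume $d^-(Y)=\kappa_0(r)$. Suppose that $Y$ splits a class $L$ avoiding $r$. Being coherent, $Y$ is $p$-clean for some $p\in L$. As above, there is a $p$-clean set $Y'$ of order less than $\ell(L)$ which contains $L$ but not $r$. Since $\ell(L)\leq\kappa_0(r)$, the set $V\sm Y'$ is not light, so $Y'$ is. If $d^-(Y')<\ell(L)$, then $d^-(Y\cup Y')<d^-(Y)$ by \eqref{sub}, because $Y\cap Y'$ splits $L$. If $d^+(Y')<\ell(L)$, then $d^-(Y\sm Y')<d^-(Y)$ by \eqref{posi}, because $Y'\sm Y$ splits $L$. Either way we get a light $p$-clean set containing $r$ of order less than $\kappa_0(r)$, a contradiction.

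Let $\kappa(x)$ be the least order of a small set containing $x$, or $\infty$ if there is none. On a class $K$ avoiding $r$, this function takes a single finite value $\kappa(K)$. Let $e$ be an arc with $r\notin K_e$, let $B$ be a witness of $e$ and let $Z$ be $r$-clean. Then
\begin{align}
K_e\subseteq Z\quad&\Longrightarrow\quad Z\cup B\text{ is $r$-clean and }d^-(Z\cup B)\leq d^-(Z),\label{cup}\\
K_e\cap Z=\emptyset\quad&\Longrightarrow\quad Z\cap B\text{ is $r$-clean and }d^-(Z\cap B)\leq d^-(Z).\label{cap}
\end{align}
Indeed, in \eqref{cup} the set $Z\cap B$ splits $K_e$, so the inequality follows from \eqref{sub}. A class split by $Z\cup B$ but not by $Z$ would be disjoint from $Z$ and split by $B$, contradicting \eqref{wit}. Statement \eqref{cap} is the dual of \eqref{cup}.

\step{Rows and columns.}
We choose small sets $M_1,M_2,\dots$ as follows. At step $i$, call $x$ \textit{uncovered} if $\kappa(x)<\infty$ and $x\notin M_1\cup\dots\cup M_{i-1}$. If there is no such vertex, stop. Otherwise let $\delta_i$ be the largest value of $\kappa$ on an uncovered vertex. Among the small sets of order at most $\delta_i$, let $M_i$ contain as many uncovered vertices with $\kappa=\delta_i$ as possible and, subject to this, be as large as possible. These vertices are the \textit{anchors} of $M_i$. The order of $M_i$ is $\delta_i$, and we call $M_i$ an \textit{in-set} if $d^-(M_i)=\delta_i$ and an \textit{out-set} otherwise. The sequence $(\delta_i)$ is non-increasing, and every small set $X$ of order at most $\delta_i$ satisfies:
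\begin{align}
&\text{if $M_i\subseteq X$, then $X=M_i$;}\label{max}\\
&\text{if $X$ contains all the anchors of $M_i$, it contains no anchor of any $M_h$ with $h>i$, $\delta_h=\delta_i$.}\label{anch}
\end{align}
In particular, if $h>i$ then $M_h$ misses an anchor of $M_i$. This follows from \eqref{anch} if $\delta_h=\delta_i$, and from the definition of $\kappa$ if $\delta_h<\delta_i$.

Define $N_h$ by removing from $M_h$ all the sets $N_i$ for which $i<h$ and $M_i$ is of the type opposite to $M_h$. The set $N_h$ is light and $r$-clean, and it contains the anchors of $M_h$, which we also call its anchors. We call $N_h$ a \textit{row} if $M_h$ is an in-set, and a \textit{column} otherwise. We check by induction that a row $N_h$ has indegree at most $\delta_h$ and, dually, that a column $N_h$ has outdegree at most $\delta_h$. When a column $N_i$ is removed from the current set $X\subseteq M_h$, the set $N_i\sm X$ contains an anchor of $M_i$. Hence $d^+(N_i\sm X)\geq\delta_i\geq d^+(N_i)$, and $d^-(X\sm N_i)\leq d^-(X)$ by \eqref{posi}.

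Every row is disjoint from every column, and together they cover all vertices with finite $\kappa$. We now cut the rows into parts; the columns are treated dually. Order the rows as $Z_1,\dots,Z_q$ and define $O_1,\dots,O_q$ as in Claim \ref{order}. If $r\notin K_e$, then no row or column splits $K_e$. If moreover $K_e$ lies in a row, let $z(e)$ be the least index such that $K_e\subseteq Z_{z(e)}$. Among the witnesses of $e$ and their complements, let $A_e$ be a light set of minimum size. Such an arc $e=uv$ is a \textit{stray} of the row $Z_a$ if $V\sm A_e$ is a witness of $e$ and
\[ u\in Z_a,\qquad K_e\cap Z_a=\emptyset,\qquad u\notin Z_{z(e)},\qquad v\notin Z_1\cup\dots\cup Z_{z(e)}. \]

\step{Choosing a stray.}
We show that every non-empty set $\Phi$ of strays contains an arc $e$ for which there is an index $z^*$ such that
\begin{equation}\label{stray}
\text{every $f\in\Phi$ with $K_f\cap A_e\neq\emptyset$ satisfies $z(f)\in\{z(e),z^*\}$.}
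\end{equation}
If $A_e$ splits $K_f$, then $K_e\subseteq K_f$ by \eqref{wit}, and $z(f)=z(e)$. So only the arcs $f$ with $K_f\subseteq A_e$ need to be considered. Let $j$ be the minimum of $\kappa(K_f)$ over $\Phi$. Let $\Phi'$ be the set of $f\in\Phi$ such that $K_f$ lies in a small set of outdegree at most $j$.

Suppose that $\Phi'$ is empty, and take $e\in\Phi$ with $\kappa(K_e)=j$. Then $K_e$ lies in a small set $Y$ of indegree $j$. By \eqref{cup}, the set $A_e\sm Y$ is small and has outdegree at most $j$. As $\Phi'$ is empty, every $f\in\Phi$ with $K_f\subseteq A_e$ satisfies $K_f\subseteq Y$. If an in-set $M_i$ contains $K_e$ or $K_f$, then $d^-(M_i\cap Y)\geq j$. So $d^-(M_i\cup Y)\leq\delta_i$, and $Y\subseteq M_i$ by \eqref{max}. Thus $K_e$ and $K_f$ lie in the same in-sets. Neither of them meets a column, so they lie in the same rows, and $z(f)=z(e)$.

Suppose now that $\Phi'$ is non-empty, and take $e=uv$ in $\Phi'$ with $z(e)$ maximum. Add $A_e$ to a small set of outdegree at most $j$ containing $K_e$. By the dual of \eqref{cup}, the result is a small set $W$ of outdegree at most $j$. If $\delta_i\geq j$ and all the anchors of $M_i$ lie in $W$, then $\delta_i=j$. By \eqref{anch}, at most one row comes from such a set $M_i$. Let $z^*$ be its index, or $z(e)$ if there is no such row.

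Let $f\in\Phi$ satisfy $K_f\subseteq A_e$, and suppose that $z(f)\notin\{z(e),z^*\}$. Put $Z=Z_{z(f)}=N_i$ and $B=V\sm A_e$. Since $f\in\Phi'$, we have $z(f)<z(e)$, so $K_e\cap Z=\emptyset$ and $v\notin Z$. Since $\delta_i\geq\kappa(K_f)\geq j$ and $z(f)\neq z^*$, some anchor of $Z$ lies outside $W$, and hence in $Z\cap B$. This set is small by \eqref{cap}, so $d^-(Z\cap B)\geq\delta_i\geq d^-(Z)$. Also $d^-(Z\cup B)\geq d^-(B)$, because $Z\cup B$ splits $K_e$. Therefore \eqref{sub} is an equality for $Z$ and $B$, and $d^-(Z\cup B)=d^-(B)$. In particular $e$ does not go from $Z\sm B$ to $B\sm Z$, so $u\notin Z$. Thus $Z\cup B$ is a witness of $e$. Its complement $A_e\sm Z$ is light and misses $K_f$, which contradicts the choice of $A_e$. This proves \eqref{stray}.

\step{The parts.}
Fix a row $Z_a$, obtained from the in-set $M$. We build a chain $Z_a=X_0\supseteq X_1\supseteq\dots\supseteq X_t=\emptyset$. Given $X_{i-1}$, let $\Phi$ be the set of strays of $Z_a$ with tail in $X_{i-1}$. If $\Phi$ is empty, set $X_i=\emptyset$ and $\mathcal{Y}_i=\emptyset$, and stop. Otherwise take $e$ and $z^*$ as in \eqref{stray}, and set
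\[ X_i=X_{i-1}\sm A_e,\qquad \mathcal{Y}_i=\{A_e,\ A_e\sm Z_{z(e)},\ A_e\sm Z_{z^*}\}. \]
The tail of $e$ has been removed, so the process ends. By \eqref{cap}, each $X_i$ is $r$-clean and has indegree at most $k$. By \eqref{posi}, the members of $\mathcal{Y}_i$ have outdegree at most $2k$. For $1\leq i\leq t$ we create a part $P$ with
\[ O_P=O_a\cup X_i,\qquad U_P=O_a\cup X_{i-1},\qquad \mathcal{Y}_P=\mathcal{Y}_i, \]
and we let $E_P$ be the set of arcs entering $Z_a$ or $M$. These parts are light and partition $Z_a\sm O_a$. The sets $O_P$ and $U_P$ are $r$-clean, have indegree at most $3k$, and form a chain. By \eqref{stray}, every stray of $Z_a$ whose tail lies in one of these parts satisfies (iv).

In a column, the dual construction writes each part as $W'\sm W''$, where $W''\subseteq W'$ are subsets of the column of outdegree at most $3k$. For such a part we put $O_P=V\sm W'$ and $U_P=V\sm W''$. Note that $U_P$ then contains all the rows. Every class avoiding $r$ lies in a part, since it is covered by the parts and split by none of them.

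\step{Verification.}
Let $e=uv$ be an arc with $r\notin K_e$ which satisfies neither (i) nor (ii). By duality, we may assume that $K_e$ lies in a part $P$ of the row $Z_z$, where $z=z(e)$. Let $M$ be the in-set from which $Z_z$ was obtained. As (i) fails, $u$ lies in no column. For the same reason, if $v$ lies in a part $P'$ of a row $Z_b$, then $K_e\subseteq O_{P'}\subseteq Z_b$, and so $b\geq z$. Hence $v\notin Z_1\cup\dots\cup Z_{z-1}$. If $b=z$, then $K_e\subseteq O_{P'}$ implies $U_P\subseteq O_{P'}$. It follows that $v\notin U_P$ in all cases.

Suppose that $u\in Z_z$. Either $u\in O_z$, or $u$ lies in a part $P'$ of $Z_z$ with $K_e\not\subseteq U_{P'}$, in which case $U_{P'}\subseteq O_P$. So $u\in O_P$, and (iii) holds.

Suppose finally that $u\notin Z_z$. Then $v\notin Z_z$, since $e\notin E_P$. If $A_e$ were a witness of $e$, then \eqref{cup} and \eqref{max} would give $v\in A_e\subseteq M$. As $e\notin E_P$, the vertex $u$ would lie in $M\sm Z_z$, and hence in a column. So $V\sm A_e$ is a witness. Now $u$ lies in $A_e\sm Z_z$, which is small by \eqref{cup}. Thus $\kappa(u)$ is finite, and $u$ lies in a part of some row $Z_a$ with $a\neq z$. The class $K_e$ misses $O_a$ because (i) fails, and it misses $Z_a\sm O_a$ because $a\neq z$. So $e$ is a stray of $Z_a$, and (iv) holds.
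\end{proofclaim}

We now set up the recursion. A \textit{frame} is a triple $(O,U,R)$ of vertex sets such that $O\subsetneq U$ and $R$ meets every class split by $O$ or by $U$. Its \textit{interior} is $Q=U\sm O$, and its \textit{cost} is $d^-(O)+d^-(U)+k|R|$. The frame \textit{owns} an arc $e$ if
\begin{itemize}
\item the head of $e$ is in $Q$, and $e$ has no sink in $O$ or has a source outside $U$; or
\item the tail of $e$ is in $Q$, and $e$ has no source outside $U$ or has a sink in $O$.
\end{itemize}
The two conditions are dual to each other, with $(O,U)$ replaced by $(V\sm U,V\sm O)$. A frame owns every arc with both ends in its interior.

Consider a frame $(O,U,R)$ together with a possibly empty family of frames, called its \textit{children}, whose interiors are disjoint subsets of $Q$. The \textit{blocks} are these interiors and the singletons formed by the other vertices of $Q$. Let $\mu$ be the sum of $\min(k,|Q'|)$ over all blocks $Q'$. An arc is \textit{free} if it is owned by the frame but by none of its children.

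\begin{claim}\label{free}
Assume that the frame and its children have cost at most $42k$.
\begin{enumerate}
\item[(a)] Let $Q'$ be a block, $X$ a set of indegree at most $42k$, and $p$ a vertex. Among the free arcs with head in $Q'$, only $O(k\min(k,|Q'|))$ have their tail in $X$ and a source outside $X$, or have $p$ as a source.
\item[(b)] For every vertex $r$, all but $O(k\mu)$ free arcs $e$ have both ends in $Q$ and satisfy $K_e\subseteq Q\sm\{r\}$.
\end{enumerate}
\end{claim}

\begin{proofclaim}
If $|Q'|\leq k$, then (a) follows from Claim \ref{head}. Otherwise $Q'$ is the interior of a child $(O',U',R')$. A free arc with head in $Q'$ is not owned by this child, so it has a sink in $O'$ and its tail is not in $Q'$. At most $42k$ of these arcs enter $U'$. The others enter $W=V\sm O'$, and Claim \ref{tensor} gives the bound $O(k^2)$.

For (b), by duality it suffices to treat the free arcs $e=uv$ which are owned through the first condition. We discard $O(k\mu)$ of them in several rounds. Discard the arcs entering $U$, and then those with a source outside $U$, which are counted by (a) with $X=U$. The remaining arcs have no sink in $O$.

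If $O\neq\emptyset$, choose for each $p\in R$ a vertex $p'\in O$ in the smallest class which contains $p$ and meets $O$. If $K_e$ meets $O$, then it is split by $O$, so it contains some $p\in R$ and hence $p'$. This vertex $p'$ is a source of $e$. As $|R|\leq42$, we can discard these arcs by (a). All the sources of the remaining arcs lie in $Q$, so by (a) with $X=O$ we can discard those with $u\in O$.

Now $u$ and $v$ both lie in $Q$. A vertex of $R\cup\{r\}$ which belongs to $K_e$ is a source or a sink of $e$, so by (a) and its dual we can discard the arcs for which there is such a vertex. For the arcs that are left, $K_e$ avoids $r$, meets $Q$, and is split by neither $O$ nor $U$. Hence $K_e\subseteq Q\sm\{r\}$.
\end{proofclaim}

\begin{claim}\label{split}
Let $(O,U,R)$ be a frame with interior $Q$, and let $m:Q\to\mathbb{R}_{\geq0}$ be such that the cost of the frame is $42k-m(Q)$. The frame can be given children so that there are $O(k\mu)$ free arcs, and each child, with interior $Q'$, has cost at most $41k-m(Q')$.
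\end{claim}

\begin{proofclaim}
Extend $m$ by $0$ outside $Q$. Define $\omega$ from $m$ by adding $k$ at each vertex of $R$, $1$ at the head of each arc entering $O$, and $1$ at the head of each arc entering $U$. Then $\omega(V)=42k$, and we apply Claim \ref{parts}. For each part $P$ meeting $Q$ we create the child
\[ O'=O_P\cup(O\cap P),\qquad U'=O_P\cup(U\cap P),\qquad R'=(R\cap P)\cup\{r\}, \]
whose interior is $Q'=Q\cap P$. A class which avoids $r$ and is split by $O'$ or $U'$ lies in $P$ and is split by $O$ or $U$. It therefore meets $R\cap P$, so the child is a frame. An arc entering $O'$ enters $O_P$, or enters $U_P$, or enters $O$ and has its head in $P$. The same holds for $U'$, with $U$ in place of $O$. So the cost of the child plus $m(Q')$ is at most $\omega(P)+12k+k\leq41k$.

By Claim \ref{free}(b), it remains to count the free arcs $e$ with both ends in $Q$ and $K_e\subseteq Q\sm\{r\}$. Each of them satisfies one of (i)--(iv) for a part $P$, and this part meets $Q$. We show that $P$ accounts for $O(k\min(k,|Q'|))$ of these arcs. In case (i), the child owns $e$, so $e$ is not free. Case (ii) gives at most $2k$ arcs. In case (iv), say with $v\in P\cap Y$, at most $2k$ arcs enter $Y$, and the others are counted by Claim \ref{free}(a) with $X=Y$. The other half of (iv) is dual.

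In case (iii), Claim \ref{tensor}(a) with $X=O_P$ and $W=V\sm U_P$ gives $O(k^2)$ arcs, and we also need the bound $O(k|Q'|)$. Since any two classes are nested or disjoint, there is an auxiliary tree on $V$ in which every class induces a subtree. For each of the at most $2|Q'|$ ordered pairs $(s,t)$ of vertices of $Q'$ adjacent in this tree, fix a maximum family of arc-disjoint paths from $s$ to $t$ in $D$. One of these pairs consists of a source and a sink of $e$, and its family uses all the arcs entering $B_e$, including $e$. The paths of a family start and end in $U_P$, so together they leave $U_P$ at most $d^-(U_P)\leq3k$ times. As $e$ leaves $U_P$, case (iii) gives at most $6k|Q'|$ arcs.
\end{proofclaim}

We finally build a rooted tree of frames, while maintaining a weight $m(x)$ on every vertex. The root is $(\emptyset,V,\emptyset)$, and all the weights start at $0$. When a frame is created, its cost plus the weight of its interior $Q$ is at most $41k$. Call the frame \textit{large} if $|Q|>42k$. In a large frame, we raise the weights of some vertices of $Q$ from $0$ to $1$ until this sum equals $42k$, and we give the frame children by Claim \ref{split}. The other frames get no children.

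Each large frame raises the weights of at least $k$ vertices, and no weight is raised twice. So there are at most $n/k$ large frames. The frames which are not large have disjoint interiors, and each vertex is left out of all the children in exactly one frame containing it. Hence the sum of $\mu$ over all frames is at most $k\cdot n/k+n+n=3n$.

The root owns every arc, so every arc is free in some frame. A large frame has $O(k\mu)$ free arcs by Claim \ref{split}. By Claim \ref{free}(b), any other frame has $O(k\mu)$ free arcs apart from those with both ends in its interior $Q$. If $D$ is simple, there are at most $|Q|^2\leq42k|Q|$ arcs of the latter kind. Summing over all frames, $D$ has $O(kn)$ arcs.

If $D$ has parallel arcs, we also apply Claim \ref{split} to the frames with $1<|Q|\leq42k$, after spreading the missing weight, which is at least $k$, evenly over $Q$. Consider the frames of this kind on a path from the root which satisfy $q<|Q|\leq2q$, for some $q$. Each of them adds at least $k/(2q)$ to the weight of more than $q$ vertices of the last one, so there are at most $84$ of them. Thus the construction ends, and every vertex lies in $O(\log(2k))$ frames which are not large. The sum of $\mu$ is now $O(n\log(2k))$. No arc has both ends in an interior of size $1$, so $D$ has $O(kn\log(2k))$ arcs.
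\end{proof}

We have not tried to optimise the constant in Theorem \ref{main}, and we do not know whether the factor $\log(2k)$ is needed when parallel arcs are allowed.

\end{document}
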